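\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{[\![#1]\!]}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Rigidity of some ancient Ricci flows asymptotic to a bubble sheet}
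\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $n\ge 4$, an ancient Ricci flow asymptotic to $\RR^2\times S^{n-2}$ with dominant linear mode is the product of the Bryant soliton and a line. The flow is only assumed to be complete, with bounded curvature on compact time intervals. No curvature sign, symmetry, soliton structure or topological condition is imposed. In particular, the linear case of the Bamler--Lai dichotomy is classified for smooth flows asymptotic to $\RR^2\times S^2$.
\end{abstract}

\maketitle

\section{\bf Introduction}

This paper is concerned with solutions of the Ricci flow
\begin{equation}
\frac{\partial g}{\partial t}=-2\Ric(g),\qquad t\in(-\infty,T),
\end{equation}
which come out of a round cylinder $\RR^k\times S^{n-k}$, $1\le k\le n-2$. They are the models for the flow near a cylindrical singularity. In dimension four the cylinders are the neck $\RR\times S^3$ and the bubble sheet $\RR^2\times S^2$. By an \emph{ancient flow} we always mean a connected solution with complete time slices and bounded curvature on compact time intervals. It is \emph{asymptotic to} $\RR^k\times S^{n-k}$ if, for some point $x$, the manifolds $(M,|t|^{-1}g(t),x)$ converge to this cylinder in the smooth Cheeger--Gromov sense as $t\to-\infty$.

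Bamler and Lai \cite[Theorem 1.1]{BL} show that, unless such a flow is the cylinder itself, its leading deviation from the cylinder is of one of two kinds. Either it is linear in the axial variables and of size $|t|^{-1/2}$, or it is quadratic and of size $(\log|t|)^{-1}$. One says that the linear, respectively the quadratic, mode is dominant. The only known example with dominant linear mode is the product of $\RR^{k-1}$ and the Bryant soliton.

When the curvature operator is nonnegative, there is no other example \cite[Theorem 1.4]{BL}. For $k=1$, classifications under positivity assumptions go back to Brendle \cite{B2,B3} and Brendle--Naff \cite{BN}.

When no sign is assumed, Bamler and Lai prove that the flow is exponentially close to the Bryant product far from its tip region. The tip region itself is left undetermined, and they point to the lack of a comparison principle as the obstacle. For $k=1$, Chan and Lai \cite{CL} identify the flow if it is a steady gradient soliton, by a scalar curvature comparison and the positive mass theorem.

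We settle the linear case for $k=2$, in all dimensions.

\begin{theorem}\label{main}
Let $(M,g(t))$ be an ancient flow asymptotic to $\RR^2\times S^{n-2}$, $n\ge4$. If the linear mode is dominant, then after a parabolic rescaling $(M,g(t))$ is isometric to the product of the $(n-1)$-dimensional Bryant soliton and a line.
\end{theorem}

Let $(\BB,g_\BB,f)$ be the Bryant soliton of dimension $n-1$, normalized by
$$\Ric=\nabla^2f,\qquad R+|\nabla f|^2=1,\qquad \min f=0.$$
Let $T_t$ be the flow of $-\nabla f$. On $\BB\times\RR$ we put
$$\bar g(t)=T_t^*g_\BB+dy^2,\qquad \bar F(x,y,t)=T_t(x),\qquad \bar r=f\circ\bar F.$$

\begin{definition}\label{asym}
An ancient flow $(M,g(t))$ is exponentially asymptotic to $\BB\times\RR$ if there are $L_0$ and open embeddings $\iota_t:\{\bar r(\cdot,t)>L_0\}\to M$, any two of which agree on their common domain, such that for all $j\ge0$ and all $t$,
$$|\nabla^j(\iota_t^*g(t)-\bar g(t))|\le C_je^{-c_j\bar r},\qquad c_j>0.$$
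\end{definition}

By \cite[Theorem 1.3]{BL}, a flow as in Theorem \ref{main} has this property after a parabolic rescaling. (Their statement uses the distance to the line of tips, which is comparable to $\bar r$ when it is large.) Theorem \ref{main} therefore follows from the next result.

\begin{theorem}\label{rigid}
An ancient flow which is exponentially asymptotic to $\BB\times\RR$ is isometric to $(\BB\times\RR,\bar g(t))$.
\end{theorem}

The unknown part of the flow is a neighborhood of a whole line, on which we have neither a uniform curvature bound nor any topological information. We attach to it a mass, averaged along the line and in time, and prove two opposite inequalities.

The mass is nonnegative because there is a distance non-increasing harmonic map heat flow from $M$ to the Bryant soliton. The use of this flow to preserve Lipschitz bounds is due to Lee--Tam \cite{LT} and Lee--Wan \cite{LW}; we combine it with a sliding argument. The mass is nonpositive by a divergence inequality. Without a flat direction, identities of this kind go back to Robinson \cite{Ro} and, for the Bryant soliton, to Brendle \cite{B1}, and the comparison in \cite{CL} plays a similar role. The main new point is Proposition \ref{div}, which accommodates the flat direction even when the sphere is two-dimensional.

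We do not treat $k\ge3$, singular flows, or the quadratic mode.

Section 2 contains inequalities for the Bryant profile. Section 3 constructs two global coordinates from the heat equation. The divergence inequality is proved in section 4, and the map to the Bryant soliton is built in section 5. We compare the two in section 6 and prove Theorem \ref{rigid} in section 7. Section 8 gives some consequences.

\section{\bf The Bryant soliton}

We write $m=n-2\ge2$ and $N=m+1$. A rotationally invariant smooth function on $\BB$ is a smooth function of $r=f\in[0,\infty)$, and a prime denotes $d/dr$. Let $V=|\nabla f|^2$, let $\varphi$ be the radius of the orbits, and let $\nu$ and $\mu$ be the radial and tangential Ricci eigenvalues. Then
\begin{equation}\label{ode}
V'=2\nu,\quad \mu=V\varphi'/\varphi,\quad \nu+m\mu=1-V,\quad V\nu'=\nu^2+m\mu^2-\nu .
\end{equation}
We recall from \cite{Br} and \cite[Chapter 1]{CC} that the sectional curvatures lie between $c(1+r)^{-2}$ and $C(1+r)^{-1}$, that $\BB$ is asymptotically cylindrical at scale $\sqrt r$, and that as $r\to\infty$
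\begin{equation}\label{bas}
\varphi^2\sim2(m-1)r,\quad \mu=\frac1{2r}+O(r^{-3/2}),\quad \nu\sim\frac m{4r^2},\quad |\nabla\Ric|=O(r^{-2}).
\end{equation}

Define
$$\sigma=\frac{\mu-\nu}V,\quad \omega=\frac{\nu\varphi^2}V,\quad p=-\frac{\omega'}\omega,\quad \lambda=\frac{1-\sigma}N-\frac p2,\quad \theta=1-p-\sigma .$$
For an independent variable $W$, put
$$\psi_0=\mu+\tfrac12pV,\qquad \psi=\psi_0-\tfrac12pW,\qquad \psi_1=\psi_0-\tfrac12p.$$
From (\ref{ode}) and the derivative of its last equation we obtain
\begin{gather}
\nu'=-(p+2\sigma)\nu=-\nu+m\sigma\mu,\qquad V\sigma'=-\tfrac{2N}m\nu\lambda,\label{id1}\\
\psi_0=\tfrac1N-\lambda V,\qquad \psi_0'=\sigma-\tfrac p2+p\psi_0=V\sigma'+\tfrac12Vp'.\label{id2}
\end{gather}
In particular $\lambda(0)=0$, so $\kappa=\lambda/V$ is smooth. With the notation $u^\bullet=\partial_ru-pu$, we have
\begin{equation}\label{square}
\tfrac1N(1-W+\sigma W)^2-\sigma^2W^2+(\sigma W-\psi)+W(\sigma W-\psi)^\bullet=\kappa(W-V)^2 .
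\end{equation}
Indeed, these quadratic polynomials in $W$ have the same constant and linear coefficients by (\ref{id2}), and both vanish at $W=V$ by (\ref{ode}).

\begin{lemma}\label{bry}
The following statements hold.
\begin{enumerate}
\item $\kappa>0$, and $\sigma$, $p$ are positive and decreasing, with
$$\sigma(0)=\frac{m-1}{m(m+3)},\qquad p(0)=\frac{2(m+1)}{m(m+3)}.$$
Thus $\sigma\le\frac1{10}$, $p\le\frac35$ if $m=2$, and $\sigma\le\frac19$, $p\le\frac49$ if $m\ge3$.
\item There is a function $\varrho$ with values in $[0,\frac54]$ such that
$$\psi_1=\sigma\,\frac{1+m\theta\varrho}N,\qquad \psi_1'\ge-2\sigma^2\varrho .$$
If $m=2$ and $p\ge\frac25$, then $\varrho\le1$.
\item $(m-1)p^2\le4\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At $r=0$ we have $\mu=\nu=1/N$ and $\lambda=0$. Hence $p=1-(m+2)\sigma$ and $Np=2(1-\sigma)$ there, which gives the initial values. Let a dot denote $d/dV$. Then $\dot\nu=-(\sigma+p/2)$ is initially negative, and (\ref{ode}) gives $V\nu\ddot\nu=-\mu<0$ wherever $\dot\nu=0$. So $p+2\sigma>0$ everywhere.

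Put $\eta=-\dot p/2$. By (\ref{id1}), the definition of $\lambda$, and the coefficient of $W^2$ in (\ref{square}),
\begin{gather*}
\dot\sigma=-\tfrac Nm\kappa,\qquad V\dot\kappa=\eta-\tfrac{m-1}m\kappa,\\
2\nu\eta+\big(1+\tfrac{2N}m\nu\big)\kappa=\tfrac1N(1-\sigma)^2-\sigma^2-p(\sigma+\tfrac p2).
\end{gather*}
At $r=0$ the last right side equals $m\sigma(0)^2$, so $\kappa(0),\eta(0)>0$. As long as $\eta\ge0$, the function $V^{(m-1)/m}\kappa$ is nondecreasing, so $\kappa>0$. At a first zero of $\eta$ we would have $\dot\kappa<0$ and
$$2\nu\dot\eta=\tfrac{2N}m\kappa\big(\tfrac{1+m\sigma}N+\sigma+p\big)-\big(1+\tfrac{2N}m\nu\big)\dot\kappa>0,$$
because the first bracket exceeds $(1-\sigma)/N$. This is impossible. So $\sigma$ and $p$ decrease. They are positive since $\sigma\to0$ and $p>-2\sigma$.

(2) Let $\Lambda=\theta-N\sigma+m\sigma\theta$, which is positive since $\theta(0)=N\sigma(0)$, and let $\varrho=N\lambda/\Lambda$. By (\ref{id1}), $\nu\theta=\sigma(1-V)$. Together with $N\nu=1-V-m\sigma V$, this gives
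\begin{equation}\label{id3}
1-V=m\sigma\theta/\Lambda,\qquad V\sigma'=-2\sigma^2\varrho .
\end{equation}
The assertions on $\psi_1$ follow from
$$\psi_1=\sigma/N+\lambda(1-V),\qquad \psi_1'=V\sigma'-\tfrac12(1-V)p'.$$
Next,
\begin{align*}
\Lambda-N\lambda&=\tfrac{m-1}2p-\sigma(1+mp+m\sigma),\\
5\Lambda-4N\lambda&=1-6\sigma-5m\sigma^2+p(2m-3-5m\sigma).
\end{align*}
The second expression is positive because $\sigma\le\frac19$, $m\sigma^2\le\frac1{16}$ and $m\sigma\le\frac{m-1}{m+3}$. If $m=2$, the first is at least $\frac3{10}(p-\frac25)$.

(3) The inequality is strict at $r=0$. Suppose that equality holds at some $r>0$, and put $s=(m-1)p$, so that $sp=4\sigma$. At this point
$$\Lambda=N\lambda(1+\tfrac s2)+\sigma(\tfrac s2+m\theta).$$
By (\ref{id2}), (\ref{id3}) and the arithmetic-geometric mean inequality,
\begin{align*}
\frac{\Lambda V}{4\sigma}\Big(\sigma-\frac{m-1}4p^2\Big)'
&=\Big(\frac{N\lambda}2+\frac{(m-1)\sigma}{2N}\Big)\Lambda-\lambda\sigma\Big(m\theta+\frac N2(1+s)\Big)\\
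&\ge\lambda\sigma\Big(\sqrt{(m^2-1)(1+\tfrac s2)(\tfrac s2+m\theta)}-1-\tfrac s2\Big).
\end{align*}
This is positive since $\theta\ge\frac3{10}$. So there is no first point of equality.
\end{proof}

For $r<0$ we set $\omega=\omega(0)e^{-p(0)r}$ and give the other functions above their values at $0$. Then $\psi_0^\bullet=\sigma-p/2$ and the bounds in Lemma \ref{bry} remain true. Moreover (\ref{square}) holds with $\ge$, because only the term $(\sigma'+p'/2)W^2\le0$ is lost from its left side.

\section{\bf Heat coordinates}

From now on $(M,g(t))$ is as in Theorem \ref{rigid}. By forward uniqueness \cite{CZ}, we may translate time and consider only $t\le0$. Recall that $R\ge0$ on an ancient flow.

We identify $E=\{\bar r\ge L_0\}$ with its image in $M\times(-\infty,0]$. After increasing $L_0$ it is closed, by completeness. We shall increase $L_0$ and decrease an exponent $\beta\in(0,\frac14)$ finitely many times. A bound $O(e^{-\beta r})$ always includes the finitely many derivatives that we need; these follow from interior parabolic estimates.

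Let $\Box=\partial_t-\Delta$. We write $d\cK_{x,t;s}=K(x,t;\cdot,s)\,dV_s$ for the conjugate heat kernel measure and $\cN_{x,t}(\tau)$ for the pointed Nash entropy, which is nonincreasing in $\tau$. We use the following results of Bamler. The first two are in \cite[sections 3, 5, 7, 8]{Ba1}, and the third is the $\eps$-regularity theorem for split points in \cite{Ba2}. For their validity on complete flows see the appendix of \cite{Ba3}.

\begin{theorem}\label{bam}
The following hold on an ancient flow, with $\tau=t-s$.
\begin{enumerate}
\item $K(x,t;\cdot,s)\le C\tau^{-n/2}e^{-\cN_{x,t}(\tau)}$ and $\Vol B_t(x,\sqrt\tau)\le C\tau^{n/2}e^{\cN_{x,t}(\tau)}$.
\item $\iint d_s^2\,d\cK_{x,t;s}\,d\cK_{x,t;s}\le C\tau$, and for every $x'$,
$$\cN_{x,t}(2\tau)\ge\cN_{x',s}(\tau)-C-C\tau^{-1/2}\int d_s(x',\cdot)\,d\cK_{x,t;s}.$$
\item For each $C_0$ there is $\delta>0$ with the following property. Suppose that $\cN\ge-C_0$ everywhere, that $\Box u_1=\dots=\Box u_n=0$ on the interval $J=[t-\delta^{-1}\ell^2,t-\delta\ell^2]$, and that for all $i,j$
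$$\ell^{-2}\int_J\int|\langle\nabla u_i,\nabla u_j\rangle-\delta_{ij}|\,d\cK_{x,t;s}\,ds\le\delta .$$
Then $|Rm|(x,t)\le(\delta\ell)^{-2}$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{coord}
There are smooth functions $r,b$ on $M\times(-\infty,0]$ with $\Box r=-1$ and $\Box b=0$, such that $(r,b):(M,g(t))\to\RR^2$ is $1$-Lipschitz and $(r-\bar r,b-y)=O(e^{-\beta\bar r})$ on $E$.
\end{lemma}

\begin{proof}
Let $\bar U=(\bar r+t,y)$, so that $\Box\bar U=O(e^{-\beta\bar r})$ on $E$. Fix $a=\beta/8$ and put
$$\vartheta=e^{-\beta(\bar r-L_0)},\qquad \Psi=e^{4a^2t}\cosh(a\bar U_1)\cosh(a\bar U_2).$$
For large $L_0$ we have $\Box\vartheta\ge\frac\beta2\vartheta\ge|\Box\bar U|$, $\Box\Psi\ge0$ and $\Box(\vartheta\Psi)\ge0$ on $E$.

For $s\ll0$, let $U_s$ be the bounded solution of the heat equation whose value at time $s$ is
$$\min\big(|\bar U|,(|s|/2-|\bar U|)_+\big)\,\bar U/|\bar U|,$$
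extended by zero. This is supported in $\{\bar r\ge|s|/2\}$ and is $(1+o(1))$-Lipschitz. The heat equation along the Ricci flow preserves this bound. At time $s$ we also have $|U_s-\bar U|\le\delta_s\Psi$, for some $\delta_s>0$ tending to $0$.

Let $A$ be the supremum of $|U_s-\bar U|/(1+\delta_s\Psi)$ over $E\cap\{t\ge s\}$, which is finite. By the maximum principle,
$$|U_s-\bar U|\le\delta_s\Psi+(A+1)(1+\delta_s\Psi)\vartheta .$$
Move any point of $E$ radially so that $\bar r$ increases by $\ell$. The Lipschitz bound then gives
$$A\le6\ell+e^{a\ell}\big(1+(A+1)e^{-\beta\ell}\big).$$
For large $\ell$ this bounds $A$ independently of $s$. We let $(r+t,b)$ be a subsequential limit of $U_s$.
\end{proof}

\begin{lemma}\label{liou}
Let $u$ be continuous and bounded above on $M\times(-\infty,0]$, with $\Box u\le0$ in the barrier sense. If $u_+\to0$ uniformly as $\bar r\to\infty$, then $u\le0$.
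\end{lemma}

\begin{proof}
Let $v_s$ solve the heat equation from time $s$, starting at a cutoff function which is $1$ on $\{\bar r\ge|s|/2\}$, is supported in $\{\bar r\ge|s|/4\}$, and is $C|s|^{-1}$-Lipschitz. Then $1-v_s\le\vartheta+o(1)\Psi$ on $E$. As $|\nabla v_s|\le C|s|^{-1}$ and $\vartheta$ takes arbitrarily small values, $v_s\to1$ everywhere. So $\cK_{x,t;s}(\{\bar r\ge|s|/4\})\to1$, and we let $s\to-\infty$ in $u(x,t)\le\int u_+\,d\cK_{x,t;s}$.
\end{proof}

\begin{lemma}\label{bounds}
We have $r\le C$ outside $E$, and $r\ge-C$, $\cN\ge-C$ everywhere. For each $S$, the volume of $\{r\le S,|b-y_0|\le1\}$ is bounded independently of $y_0$ and $t$.
\end{lemma}

\begin{proof}
Suppose that $r<C_0$ on $\partial E$. Since $\Box e^{-r/2}\ge0$, Lemma \ref{liou} applies to the function equal to $(e^{-C_0/2}-e^{-r/2})_+$ outside $E$ and to $0$ on $E$. So $r\le C_0$ outside $E$.

The map $(r+t,b)$ solves the heat equation and is $1$-Lipschitz, so its variance under $\cK_{x,t;t-\tau}$ is at most $4\tau$. Hence this measure gives mass at least $\frac34$ to
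$$\Sigma=\{|r-r(x,t)-\tau|\le4\sqrt\tau,\ |b-b(x,t)|\le4\sqrt\tau\}\subset M\times\{t-\tau\}.$$
For large $\tau$, balls of radius $\sqrt\tau$ centered in $\Sigma$ have volume at least $c\tau^{n/2}$. By Theorem \ref{bam}(2), some $x'\in\Sigma$ satisfies $\int d(x',\cdot)\,d\cK\le C\sqrt\tau$. Parts (1) and (2) now give $\cN_{x,t}(2\tau)\ge-C$, and monotonicity gives the bound at all scales.

If $r(x,t)<0$, choose $\tau$ with $r(x,t)+\tau-4\sqrt\tau=C_0+1$. Then $\Sigma\subset E$ and $\Vol\Sigma\le C\tau^{1+m/4}$, while $K\le C\tau^{-1-m/2}$. So $\tau$, and hence $-r(x,t)$, is bounded.

Finally, fix a large $\tau$. As $x$ ranges over $\{r\le S,|b-y_0|\le1\}$, the sets $\Sigma$ lie in one subset of $E$ of bounded volume. The volume bound follows by integrating in $x$, since $R\ge0$ implies $\int K(x,t;x',t-\tau)\,dV_t(x)\le1$.
\end{proof}

We introduce the notation
\begin{gather*}
e=\nabla b,\quad W=|\nabla r|^2,\quad Z=1-W,\quad w=1-|e|^2,\quad z=\langle\nabla r,e\rangle,\\
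H=\nabla^2r,\qquad B=\nabla^2b,\qquad \cE=\Ric-H .
\end{gather*}
The Lipschitz bound says that
\begin{equation}\label{gram}
0\le W\le1,\qquad 0\le w\le1,\qquad z^2\le Zw .
\end{equation}
Let $\Div$ be the divergence for the measure $d\fm=e^rdV$, let $\cL=\Div\nabla$, and let $D=\partial_t+\nabla_{\nabla r}$. Thus $\Box=D-\cL$. The functions
$$Y_1=Dr=\cL r-1,\qquad Y_2=Db=\cL b,\qquad P=R-2\Delta r+Z$$
vanish on the model. The last one is Perelman's weighted scalar curvature \cite{P} plus $1$. Direct calculation gives
\begin{gather}
\Box P=2|\cE|^2,\qquad \tr\cE=P+Y_1,\qquad \Div\cE=\tfrac12\nabla P,\label{bianchi}\\
\frac d{dt}\int u\,d\fm=\int(Du-Pu)\,d\fm .\label{transport}
\end{gather}

For $0<\eps\le1$, $y_0\in\RR$ and $t_0\le0$, we use the weight
$$\chi=\operatorname{sech}(\eps(b-y_0))\operatorname{sech}(\eps(t-t_0)).$$
The derivatives of $r$ and $b$ are bounded on compact time intervals by Bernstein's estimates. So completeness and Lemma \ref{bounds} justify integration by parts against $\chi\phi(r)$ whenever $\phi$ vanishes for large $r$. We denote by $\phi_S(r)$ a translate of a fixed nonincreasing cutoff function, equal to $1$ for $r\le S$ and to $0$ for $r\ge S+1$.

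\begin{lemma}\label{Plem}
We have $Y_1^2\le P$ and $Y_2^2\le P$. The integral of $P+|H|^2+|B|^2$ over $\{r\le S,\ |b-y_0|\le1,\ t_0-1\le t\le t_0\}$ is bounded independently of $y_0,t_0$.
\end{lemma}

\begin{proof}
For $a\in\RR^2$ and $\delta>0$, let $u=a_1r+a_2b$ and
$$Q=R-2\Delta u+(1+\delta)(|a|^2-|\nabla u|^2).$$
Then $\Box Q=2|\Ric-\nabla^2u|^2+2\delta|\nabla^2u|^2$, which is at least $c_\delta Q^2$ where $Q<0$. As the flow is ancient, $Q\ge0$. Letting $\delta\to0$ and expanding about $a=(1,0)$, we find $P\ge0$, $Y_1^2\le PZ$ and $Y_2^2\le Pw$.

Take $\eps=1$ and $u=\chi\phi_S$ in (\ref{transport}), with $S$ large. The function $Y_1$ is bounded on the support of $\phi_S'$, and $|Y_2|\le\sqrt P$. This bounds the integral of $P$. The other bounds follow by integrating $\Box Z=2|H|^2$ and $\Box w=2|B|^2$ against $\chi\phi_S\,d\fm\,dt$.
\end{proof}

\section{\bf A divergence inequality}

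We evaluate the functions of section 2 at $r$ and $W$, and set
\begin{align*}
A&=\sigma W-(1-w)\psi+\tfrac p4Ww^2+\tfrac p2z^2,\\
X&=\omega\Big(H\nabla r+A\nabla r+2\psi ze+z\big(B\nabla r-He+Y_1e-Y_2\nabla r\big)\Big).
\end{align*}
The vector field $X$ is locally Lipschitz and vanishes on the model.

\begin{proposition}\label{div}
We have
$$\Div X=\omega\cJ+\tfrac12\omega DW+\omega(A+2\psi)Y_1+O\big((|Y_1|+|Y_2|)(|z|+|\nabla z|)\big),$$
where $\cJ\ge0$. Moreover, there is $c>0$ such that $\cJ\ge c\sigma w$ wherever $w,Z\le c$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We have $\nabla W=2H\nabla r$, $\nabla w=-2Be$, $\nabla z=He+B\nabla r$ and $\Div(H\nabla r)=|H|^2+\frac12DW$. Since $B\nabla r-He=[\nabla r,e]$, the vector field multiplying the last $z$ in $X$ has weighted divergence $-Y_2$. The terms $zH(e,\nabla r)$ and $zB(\nabla r,\nabla r)$ cancel, and the formula holds with
\begin{align*}
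\cJ={}&|H|^2-|He|^2+2\psi H(e,e)+\gamma H(\nabla r,\nabla r)-2\psi Y_1\\
&+|B\nabla r|^2-pWwB(e,\nabla r)+A+WA^\bullet+2\psi^\bullet z^2,
\end{align*}
where $\gamma=2\sigma-p(w-\frac12w^2)$.

The terms containing $B$ add up to at least $-\frac14p^2W^2w^2(1-w)$. Put $Q=\mathrm{Id}-e\otimes e$ and $\tilde H=H-\psi\,\mathrm{Id}$. Since $\tr H=Z+Y_1$ and $\tr Q=N+w$, the first line equals
$$2\psi Z-(N+w)\psi^2+\gamma\psi W+\tr(\tilde HQ\tilde H)+\gamma\tilde H(\nabla r,\nabla r).$$
The eigenvalues of $Q$ are $w,1,\dots,1$. Completing the square in each entry of $\tilde H$ in an eigenbasis, and using (\ref{gram}), we bound the last two terms from below by
$$-\frac{\gamma^2}4\Big(W^2+\frac{2Wz^2}{1+w}+\frac{z^4}{w(1+w)}\Big)\ge-\frac{\gamma^2}4\Big(W^2+\frac{1+W}{1+w}z^2\Big).$$
If $w=0$, then $z=0$ and the quartic term is absent.

We collect terms, using $\psi_0^\bullet=\sigma-p/2$. Since $N\psi=Z+\sigma W+N\lambda(W-V)$, formula (\ref{square}) shows that the terms free of $w$ and $z$ add up to at least
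$$(\kappa-N\lambda^2)(W-V)^2=N\kappa\psi_0(W-V)^2\ge0 .$$
The other terms give
\begin{equation}\label{J}
\cJ\ge w\big(\Gamma_0Z^2+2\Gamma_1ZW+\Gamma_2W^2\big)+z^2(\Upsilon_0Z+\Upsilon_1W),
\end{equation}
where
\begin{align*}
\Gamma_0&=\psi_0-\psi_0^2,\qquad 2\Gamma_1=2\Gamma_0+\sigma-p+\tfrac14wp(1+2\psi_0),\\
\Gamma_2&=(1-\tfrac w2)\big(\sigma p+(1-2p)\psi_1+\psi_1'-\psi_1^2\big)+\tfrac w2(\sigma+\psi_1-\psi_1^2)\\
&\qquad-\tfrac14p^2\big(2w-2w^2+\tfrac14w^3\big),\\
\Upsilon_0&=2\sigma-\frac p2-\frac{\gamma^2}{4(1+w)},\qquad
\Upsilon_1=\sigma-p\psi_1+\psi_1'-\frac{\gamma^2}{2(1+w)}.
\end{align*}

\emph{Step 2.} We claim that
\begin{equation}\label{G2}
\Gamma_2\ge c\sigma,\qquad\text{and}\qquad \Gamma_2\ge2\sigma(0.3-w)_+^2\ \text{ if }m=2 .
\end{equation}
Write $x=\psi_1/\sigma=(1+m\theta\varrho)/N$. By Lemma \ref{bry},
$$\frac{\Gamma_2}\sigma\ge\Big(1-\frac w2\Big)\alpha_1+\frac w2\alpha_2-\frac{2w-2w^2+\frac14w^3}{m-1},$$
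where
$$\alpha_1=p+x(1-2p-\sigma x)-2\sigma\varrho,\qquad \alpha_2=1+x-\sigma x^2 .$$
For fixed $p$ and $\sigma$, these are concave in $\varrho$. So it is enough to check the endpoints of the ranges in Lemma \ref{bry}(2).

Let $m\ge3$. Then $\alpha_2\ge1$. If $\varrho=0$, then $\alpha_1\ge\frac1{2N}$. If $\varrho=\frac54$, then $\frac12\le x\le\frac54$. At these two values of $x$, $\alpha_1$ equals $\frac12-\frac{11}4\sigma$ and $\frac54-\frac32p-\frac{65}{16}\sigma$, which are at least $\frac18\ge\frac1{2N}$. Hence
$$\frac{\Gamma_2}\sigma\ge\frac1{2N}+\Big(\frac12-\frac1{4N}-\frac2{m-1}\Big)w+\frac7{4(m-1)}w^2 .$$
This polynomial has negative discriminant for $m=3,4,5$ and positive coefficients for $m\ge6$.

Let $m=2$. There are three endpoints.
\begin{enumerate}
\item If $\varrho=0$, then $x=\frac13$, $\alpha_1\ge0.32$ and $\alpha_2\ge1.32$.
\item If $\varrho=1$ and $\frac25\le p\le\frac35$, then $x=1-\frac23(p+\sigma)\ge\frac8{15}$, so $\alpha_2\ge1.5$. Also $\alpha_1$ decreases with $\sigma$, and at $\sigma=\frac1{10}$ it equals $(1454-3170p+2900p^2)/2250\ge0.26$.
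\item If $\varrho=\frac54$ and $p\le\frac25$, then $\frac34\le x\le\frac76$. So $\alpha_1\ge0.15+0.2x-0.1x^2\ge0.24$ and $\alpha_2\ge1.69$.
\end{enumerate}
The resulting lower bounds are $l(w)+2w^2-\frac14w^3$, where $l(w)$ is
$$0.32-1.5w,\qquad 0.26-1.38w,\qquad 0.24-1.275w,$$
respectively. On $[0,\frac12]$ each is at least $l(w)+\frac{15}8w^2$, which has negative discriminant. On $[\frac12,1]$ each is increasing. On $[0,0.3]$ we have $l(w)-\frac14w^3\ge0.18-1.2w$. This proves (\ref{G2}).

\emph{Step 3.} We have $w-\frac12w^2\le\min\big(\frac12,(2-\sqrt3)(1+w)\big)$. With $p^2\le4\sigma$ and $\sigma\le\frac19$, this gives $\gamma^2\le0.54(1+w)\sigma$. Since $p\theta\le\frac14$, we also have $px\le\frac pN+\frac{5m}{16N}\le0.43$. Hence
$$\Upsilon_1\ge\sigma(1-0.43-0.28-0.27)\ge0 .$$
By (\ref{gram}) and (\ref{J}),
$$\cJ\ge w\big(\tilde\Gamma_0Z^2+2\Gamma_1ZW+\Gamma_2W^2\big),\qquad \tilde\Gamma_0=\Gamma_0+\min(\Upsilon_0,0).$$
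Put $s=p^2/(4\sigma)\le1/(m-1)$ and $\xi=x(1-p-\sigma x)\ge0$. Then $\Gamma_0=\frac p2+\sigma(\xi-s)$, which is positive because $0<\psi_0<1$. Using $2\psi_0\ge p$ and $p\le\frac35$, we get
$$\Gamma_0+\Upsilon_0\ge\sigma(1.86+\xi-s)>0,\qquad 2\Gamma_1\ge\sigma\big(1+2\xi-s(2-\tfrac83w)\big).$$
So $\cJ\ge0$ if $\Gamma_1\ge0$.

If $\Gamma_1<0$, then $s>\frac12$. Hence $m=2$, $p>4\sigma$ and $\Upsilon_0<0$. Now $\frac13\le x\le\frac76$, so $\xi\ge0.12$. It follows that
$$\tilde\Gamma_0\ge0.98\sigma,\qquad |\Gamma_1|\le\tfrac43\sigma(0.3-w).$$
By (\ref{G2}), $\Gamma_1^2\le\tilde\Gamma_0\Gamma_2$, and again $\cJ\ge0$. The last assertion follows from $\tilde\Gamma_0\ge0$, $\Gamma_1\ge-\sigma$ and $\Gamma_2\ge c\sigma$.
\end{proof}

\section{\bf A map to the Bryant soliton}

We consider maps $F:M\times(-\infty,0]\to(\BB,g_\BB)$ satisfying
\begin{equation}\label{hm}
\partial_tF=\tau(F)-\nabla f\circ F,
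\end{equation}
where $\tau(F)$ is the tension field for $g(t)$. Equivalently, $T_{-t}\circ F$ is a harmonic map heat flow into the Ricci flow $T_t^*g_\BB$.

Let $h=\mathrm{Id}-dF\,dF^*$, an endomorphism of $F^*T\BB$. Thus $F$ is $1$-Lipschitz if and only if $h\ge0$. Let $\cR(h)_{ab}=R^\BB_{acbd}h_{cd}$, so that $\cR(\mathrm{Id})=\Ric_\BB$, and $\cR(h)\ge0$ when $h\ge0$. In an evolving orthonormal frame on $M$ the curvature of $M$ cancels from the Bochner formula, and we obtain
\begin{gather}
\Box\,dF=-\cR(h)\,dF,\qquad \Box\,\partial_tF=-\cR(h)\,\partial_tF+2R_{ij}\nabla_i\nabla_jF,\label{dF}\\
\Box h=\cR(h)(\mathrm{Id}-h)+(\mathrm{Id}-h)\cR(h)+2\sum_{i,j}\nabla_i\nabla_jF\otimes\nabla_i\nabla_jF.\label{heq}
\end{gather}
The second formula uses the contracted Bianchi identity. By the maximum principle, $h\ge0$ is preserved; compare \cite{LT,LW}. Hence a $1$-Lipschitz initial map with bounded derivatives gives a solution up to time $0$, with local bounds on all derivatives.

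\begin{proposition}\label{map}
There is a solution $F$ of (\ref{hm}) on $M\times(-\infty,0]$ with $h\ge0$ and $d(F,\bar F)\le Ce^{-\beta r}$ on $E$.
\end{proposition}

\begin{proof}
Let $\bar F_a=T_a\circ\bar F$. Call $a\ge0$ \emph{attainable} if there are $1$-Lipschitz maps $(M,g(t))\to\BB$, $t\le0$, each with bounded derivatives, whose distance from $\bar F_a$ is $O(1/r)$ uniformly in $t$.

\emph{Step 1: some $a_0$ is attainable.} Take a smooth $1$-Lipschitz radial map of $\BB$ which sends a very large ball to the tip and is an inward translation near infinity. Compose $\bar F$ with this map and then with $T_1$, and extend by a constant to $M$. Since $T_1^*g_\BB\le(1-c(1+f)^{-2})g_\BB$, the exponentially small difference between $g$ and $\bar g$ is absorbed. The resulting maps are $O(1/r)$-close to some $\bar F_{a_0}$, because $|\nabla f|=1-O(1/f)$.

\emph{Step 2: a distance estimate.} Let $a\le a_0$, let $F$ be a $1$-Lipschitz solution, and put $d=d(F,\bar F_a)$. Where $0<d\le100$ and $r$ is large,
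\begin{equation}\label{dist}
\Box d\le C(a+d^3)r^{-2}+Ce^{-\beta r}.
\end{equation}
To see this, note that $\bar F_a$ is $(1+Ce^{-\beta r})$-Lipschitz and solves (\ref{hm}) up to $Car^{-2}+Ce^{-\beta r}$, by (\ref{bas}). Let $\gamma$ be the minimizing geodesic between the two images. The drift contributes $-\int_\gamma\Ric(\gamma',\gamma')$ to $\Box d$. The second variation contributes minus the sum of the index forms of the normal Jacobi fields whose end values are given by $dF(e_i)$ and $d\bar F_a(e_i)$. Up to $O(d^3r^{-2})$, we may replace these by the fields $J_i$ which are linear in a parallel frame. By convexity, $\sum J_i\otimes J_i\le(1+Ce^{-\beta r})\mathrm{Id}$. So this contribution is at most
$$(1+Ce^{-\beta r})\int_\gamma\Ric(\gamma',\gamma')+Cd^3r^{-2},$$
and (\ref{dist}) follows.

In particular there is $K_0$, independent of $F$ and $a$, such that for $L\ge K\ge K_0$ the function $K/r+100e^{-(r-L)/2}$ is a barrier for $d$ on $\{r\ge L\}$, as long as $d\le100$ there. If $d$ lies below this barrier, then $d\le2$ for $r\ge L+10$. The Lipschitz bound then gives $d\le50$ for $r\ge L$.

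\emph{Step 3: the attainable $a\le a_0$ form a closed set.} Let $a$ be attainable, and start (\ref{hm}) at time $s$ from the given map. For large $K=L$ independent of $s$, Step 2 and continuity in time show that $d$ stays below the barrier. As $s\to-\infty$, a subsequence converges to an ancient $1$-Lipschitz solution $F$ with $d=O(1/r)$.

For this solution we may take $K=K_0$. Indeed, Lemma \ref{liou} applies to the positive part of $d$ minus the barrier, extended by zero to $\{r\le L\}$. By Step 2 we may then lower $L$ in unit steps to $K_0$. Hence
\begin{equation}\label{unif}
d(F,\bar F_a)\le C/r\qquad\text{for }r\ge K_0,
\end{equation}
with $C$ independent of $a$. These solutions subconverge when $a$ converges.

\emph{Step 4: the least attainable $a$ is $0$.} Suppose that $a>0$, and let $F$ satisfy (\ref{unif}). After rescaling lengths by $r^{-1/2}$, both Ricci flows have bounded geometry. The two maps differ by $O(r^{-3/2})$, and so do the equations they satisfy. By interior estimates, $dF-d\bar F_a=O(r^{-3/2})$.

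Thus, for $r\ge L$ with $L$ large, $h$ is small, its tangential block is at least $a/(2r)$, and its mixed block is $O(r^{-3/2})$. Its radial entry is nonnegative, so
\begin{equation}\label{tang}
h(v,v)\ge\frac a{4r}|v^{\mathrm{tan}}|^2-\frac{C_a}{r^2}|v|^2 .
\end{equation}
Let $u$ be the least eigenvalue of $h$. By (\ref{heq}), $\Box u\ge0$ everywhere, and $\Box u\ge car^{-3}$ for $r\ge L$. Lemma \ref{liou} gives $u\ge\delta(r^{-2}-Lr^{-3})$ on $\{r\ge L\}$ for some $\delta>0$. A second application gives $u\ge\delta/(8L^2)$ on $\{r\le2L\}$.

A convex combination of these bounds with (\ref{tang}) yields $h\ge\delta'\Ric_\BB$ everywhere, for some $\delta'>0$. Since $T_{-s}^*g_\BB\le g_\BB+Cs\Ric_\BB$ for $0\le s\le1$, the maps $T_{-s}\circ F$ are $1$-Lipschitz for small $s>0$. So $a-s$ is attainable.

\emph{Step 5.} Let $F$ satisfy (\ref{unif}) with $a=0$. Choose $L$ large and then $K$ large, and let $A_0$ be the supremum of $r(d-Ke^{-\beta r})_+$ over $\{r\ge L\}$. It is finite by (\ref{unif}). By (\ref{dist}),
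$$\Box(d-Ke^{-\beta r})\le CA_0r^{-3}\le\Box\big(A_0/(2r)\big).$$
Lemma \ref{liou} gives $A_0\le A_0/2$, so $A_0=0$.
\end{proof}

We fix such an $F$ and define
\begin{gather*}
\bF=(F,b):M\to\BB\times\RR,\qquad \bh=\mathrm{Id}-d\bF\,d\bF^*,\qquad \rho=f\circ F,\\
q=\rho-r,\qquad \Theta=\tr\bh+q=\tr h+w+q,\qquad \Xi=DF .
\end{gather*}
The tensors $\bh,q,\Xi$ are $O(e^{-\beta r})$ on $E$, and (\ref{heq}) also holds for $\bF$ and $\bh$. We call $\Theta$ the defect.

\begin{lemma}\label{defect}
The function $q$ is bounded and nonnegative, and
$$\Box q=\langle\Ric_\BB,h\rangle,\quad \Box\Theta\ge2|\nabla d\bF|^2,\quad |\bh|\le C\tr\bh,\quad |\Xi|^2\le2P\Theta .$$
\end{lemma}

\begin{proof}
We have $\Box\rho=-1+\langle\Ric_\BB,h\rangle\le-V(\rho)\le-|\nabla\rho|^2$, so $\Box e^{-\rho/2}\ge0$. As in Lemma \ref{bounds}, $\rho$ is bounded outside $E$. So $q$ is bounded, and $q\ge0$ by Lemma \ref{liou}.

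By (\ref{heq}), $\Box\tr\bh\ge2|\nabla d\bF|^2$. By (\ref{dF}),
$$\Box|dF(e)|\le2|\nabla dF||B|\le\tfrac12\Box\tr\bh .$$
So $|dF(e)|\le\frac12\tr\bh$ by Lemma \ref{liou}. This bounds the off-diagonal block of $\bh$; its diagonal blocks $h$ and $w$ are nonnegative.

Finally, (\ref{dF}) gives $\Box\Xi=-\cR(h)\Xi+2\cE_{ij}\nabla_i\nabla_jF$. For $\delta>0$, the function $Q=P/\delta+2\delta\Theta-2|\Xi|$ therefore satisfies $\Box Q\ge2\delta|\nabla dF|^2$. Since $|\Xi|\le\sqrt n|\nabla dF|+2$, we have $\Box Q\ge c\delta Q^2$ where $Q\le-8$. As the flow is ancient, $Q\ge-8$. Lemma \ref{liou} then gives $Q\ge0$, and we optimize in $\delta$.
\end{proof}

\section{\bf Decay of the defect}

For large $L_0$, $\bF$ is a diffeomorphism from $\{\rho>L_0\}$ onto $\{f>L_0\}\times\RR$. Wherever $\bF$ is a diffeomorphism, we use it as a coordinate system. Then $g^{-1}=\mathrm{Id}-\bh$ and $r=f-q$. Moreover $|\nabla d\bF|\le C|\nabla\bh|$ when $\bh$ is small, since $\nabla d\bF$ is a difference of Christoffel symbols.

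In these coordinates (\ref{heq}) is the Ricci--DeTurck equation with a drift. We regard it, together with the equation for $q$, as a linear parabolic system with controlled coefficients. Thus for large $r$, and for derivatives in space and time of any fixed order,
\begin{equation}\label{local}
|\partial^j\bh|+|\partial^jq|\le C\iint\Theta\,dV\,dt,
\end{equation}
where the integral is over the backward parabolic ball of radius $1$. The next lemma extends this to the tip region when the defect is small.

\begin{lemma}\label{reg}
Let $S>L_0+1$, and let $\fd(y_0,t_0)$ be the integral of $\Theta$ over
$$\{\rho\le S+9,\ |b-y_0|\le9,\ t_0-9\le t\le t_0\}.$$
There are $\delta_S,C_S>0$ such that the following holds if $\fd(y_0,t_0)\le\delta_S$. For $t_0-1\le t\le t_0$, $\bF$ maps $\{\rho<S,|b-y_0|<2\}$ diffeomorphically onto $\{f<S,|y-y_0|<2\}$, and there $|\partial^j\bh|+|\partial^jq|\le C_S\fd(y_0,t_0)$ for $j\le2$.
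\end{lemma}

\begin{proof}
Let $(x,t)$ satisfy $\rho\le S+5$, $|b-y_0|\le5$ and $t_0-5\le t\le t_0$. Let $v_i$ be normal coordinates at $\bF(x,t)$, cut off at a fixed radius and composed with $\bF$. Write $d=\min(1,d(\bF,\bF(x,t)))$. Since $d\bF$ is bounded,
$$|\Box v_i|\le C,\quad |\langle\nabla v_i,\nabla v_j\rangle-\delta_{ij}|\le C(\Theta1_{\{d<1\}}+d^2),\quad \int d^2\,d\cK_{x,t;s}\le C(t-s).$$
Let $\delta$ and $J$ be as in Theorem \ref{bam}(3), with $\ell$ small. Let $u_i$ solve the heat equation and agree with $v_i$ at the initial time of $J$. Then $|u_i-v_i|\le C\ell^2$. Integrating $\Box(u_i-v_i)^2$ gives $\int_J\int|\nabla(u_i-v_i)|^2d\cK\,ds\le C\ell^4$.

By the heat kernel bound, the quantity in Theorem \ref{bam}(3) is at most $C\ell+C_\ell\fd$. Choosing $\ell$ and then $\delta_S$ small, we obtain $|Rm|(x,t)\le C$.

The flow is noncollapsed, so on a slightly smaller region we have bounded geometry and bounds on all derivatives of $\bF$ and $q$. Thus $\Theta$ is uniformly small there if $\delta_S$ is small. By completeness, $\bF$ is a covering map over $\{f<S+2,|y-y_0|<3\}$. It has one sheet, as one sees where $f>L_0$. The estimate now follows as in (\ref{local}).
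\end{proof}

Fix a large $L_1$, and for the weight $\chi$ of section 3 put
$$\cI=\cI(\eps,y_0,t_0)=\iint_{\{r\le L_1\}}\chi\Theta\,dV\,dt .$$
Call a scalar function $u$ \emph{admissible} if it is a polynomial in contractions of $\nabla r,e,H,B$, of degree at most $2$ in $(H,B)$, whose coefficients are Lipschitz functions of $r$ vanishing for large $r$. Its value on the model is a function $\bar u(r)$, which we extend by a constant to $r<0$.

\begin{lemma}\label{compare}
If $L_1$ is large and $\eps$ is small, then
\begin{equation}\label{ext}
\iint\chi\Theta\,e^{(1-\beta/2)r}\,dV\,dt\le C\cI .
\end{equation}
If $u$ is admissible and $\tilde\chi$ is a function of $(b,t)$ with $|\tilde\chi|\le\chi$, then
\begin{equation}\label{adm}
\Big|\iint\tilde\chi u\,d\fm\,dt-\iint_{\BB\times\RR\times(-\infty,0]}\tilde\chi(y,t)\,\bar u(f)\,e^f dV\,dt\Big|\le C_u\cI .
\end{equation}
The constants do not depend on $\eps,y_0,t_0$.
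\end{lemma}

\begin{proof}
For a large constant $K$, (\ref{heq}) shows that $\tilde\Theta=\Theta+K|\bh|^2$ satisfies $\Box\tilde\Theta\le Cr^{-1}\tilde\Theta$ for large $r$. Let
$$\phi=\min\big(e^{(1-\beta/2)r},\,K'e^{\beta r/2}\big).$$
For $r\ge L_1-1$ and small $\eps$, we have $(-\partial_t-\Delta+R)(\chi\phi)\ge\frac\beta4\chi\phi$ in the sense of distributions. Integrate the inequality for $\tilde\Theta$ against $(1-\phi_{L_1-1})\chi\phi$. The integrals converge since $\Theta=O(e^{-\beta r})$, and the boundary term at $t=0$ has the favorable sign. Letting $K'\to\infty$ gives (\ref{ext}).

For (\ref{adm}), choose $S$ so that $\rho<S$ on the support of $u$, and divide the $(b,t)$ half plane into unit squares. Over a square with $\fd\le\delta_S$, the two integrals differ by at most $C\chi\fd$, by Lemma \ref{reg}. Over any other square, each of them is at most $C\chi\le C\chi\fd/\delta_S$, by Lemmas \ref{bounds} and \ref{Plem}. The sum of $\chi\fd$ over all squares is at most $C\cI$ by (\ref{ext}).
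\end{proof}

\begin{proposition}\label{decay}
For all sufficiently small $\eps>0$ and all $y_0,t_0$, we have $\cI\le\eps^{-2}e^{\eps t_0}$.
\end{proposition}

\begin{proof}
Otherwise there are weights $\chi_i$ with $\eps_i\to0$ and $\cI_i>\eps_i^{-2}e^{\eps_it_i}$. All limits below are taken along a fixed free ultrafilter. Put
$$\av u=\lim_i\cI_i^{-1}\iint\chi_iu\,d\fm\,dt .$$
By (\ref{adm}), this is finite when $u$ is admissible and $\bar u=0$.

When we integrate by parts, the boundary terms at $t=0$ are $O(\eps_i^{-1}e^{\eps_it_i})=o(\cI_i)$. Terms in which a derivative of $\chi_i$ multiplies an admissible function are also $o(\cI_i)$. Indeed, (\ref{adm}) applies with $\tilde\chi=\eps_i^{-1}\partial\chi_i$, and the model integral is zero or a boundary term. So (\ref{transport}) gives
\begin{equation}\label{Pavg}
\av{\phi P}=\av{\phi'Y_1}
\end{equation}
for any $C^1$ function $\phi(r)$ vanishing for large $r$. If moreover $\phi\ge0$, then testing $\Box u\ge0$ against $\chi_i\phi$ gives
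\begin{equation}\label{super}
\av{u(\phi'+W\phi'')}\le\av{u(\phi P-2\phi'Y_1)}
\end{equation}
for $u=\Theta$. It also holds for $u=P$ if $\phi$ is supported where (\ref{local}) is valid. We shall show that $\av{\Theta1_{\{r\le L_1\}}}=0$, which contradicts the definition of $\cI_i$.

\smallskip
\emph{Step 1: averages in the exterior.} Let $u$ be a tensor which is built from the jets of $\bh$ and $q$ and vanishes on the model. In the coordinates $\bF$, average $u$ over $O(N)$, integrate against $\cI_i^{-1}\chi_i\,dy\,dt$, and pass to the limit. We obtain an invariant tensor $\hat u$ on the end of $\BB$, where we again write $r$ for $f$.

By (\ref{local}) and (\ref{ext}), $\hat u$ and its derivatives are $O(e^{-(1-\beta/2)r})$. Derivatives in $y$ and $t$ have average zero. Since $\bh,q=O(e^{-\beta r})$, quadratic terms have average $O(e^{-(1+\beta/2)r})$. We write $\approx$ for equality up to such errors.

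On $\BB$, a radial function satisfies $\cL u=Vu''+u'$, and $e^fdV$ has radial density $1/(VG)$, where $G'=-G/V$. Thus $G$ is comparable to $r^{-m/2}e^{-r}$, and the errors are exponentially small relative to $G$.

\smallskip
\emph{Step 2: $P$ has average zero.} In the coordinates $\bF$ we have $D=\partial_t+D\bF$, with $D\bF=(\Xi,Y_2)$. The Lie derivative of $g$ along $D$ is $-2\cE$. Write $\hat\Xi=-\nabla v$ with $v$ radial. Then $\hat Y_1\approx-\langle\nabla f,\nabla v\rangle$, and $\hat\cE\approx\nabla^2v$ apart from a component $dr\,dy$. That component affects neither the trace nor the radial part of the divergence. By (\ref{bianchi}),
$$\hat P\approx\cL v,\qquad \tfrac12\nabla\hat P\approx\Div\nabla^2v=\nabla\cL v .$$
Hence $\nabla\hat P\approx0$, and so $\hat P\approx0$.

Apply (\ref{super}) with $u=P$ and $\phi=(e^{-\beta L/2}-e^{-\beta r/2})_+\phi_S$, where $L$ is large. The corner at $r=L$ has the favorable sign. For $L<r<S$ we have $\phi'+W\phi''\ge\frac\beta4e^{-\beta r/2}$, which dominates $|\phi P-2\phi'Y_1|\le Ce^{-\beta r}$. The contribution of $[S,S+1]$ tends to $0$ as $S\to\infty$, because $\hat P=o(G)$. So $P$ has average zero on every bounded range of $r>L$.

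By Lemma \ref{defect} and the Cauchy--Schwarz inequality, $\hat\Xi=0$ for large $r$. Therefore $\hat Y_1\approx0$. Now (\ref{Pavg}) shows that $\av{\phi_SP}\to0$ as $S\to\infty$. Since $P\ge0$,
\begin{equation}\label{P0}
\av{\phi_SP}=\av{\phi_SY_1^2}=\av{\phi_SY_2^2}=0\qquad\text{for all }S .
\end{equation}
It follows that $\av{uY_1}=0$ for every admissible $u$ of degree $0$ in $(H,B)$. Indeed, $\av{\bar u(r)Y_1}=0$ by (\ref{Pavg}), and $\av{(u-\bar u(r))^2}$ is finite.

\smallskip
\emph{Step 3: the mass is nonnegative.} Let $h_1,h_2\ge0$ be the radial and tangential eigenvalues of $\hat h$. By (\ref{heq}), $-\cL\hat h\approx2\cR(\hat h)$. Put $\zeta=2\nu/m+2\mu^2/V$, which is comparable to $r^{-2}$. Then
\begin{align*}
-\cL h_1&\approx2\nu h_1+m\zeta(h_2-h_1),& -\cL\hat q&\approx\nu h_1+m\mu h_2,\\
-\cL h_2&\approx2\mu h_2+\zeta(h_1-h_2),& -\cL\hat w&\approx0 .
\end{align*}
Set $u_j=h_j/G$ and $k_j=-h_j'/G$. Up to exponentially small terms,
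$$u_j'=u_j/V-k_j,\qquad k_1'=O(r^{-2})|u|,\qquad k_2'=u_2/r+O(r^{-3/2})|u| .$$
Apart from an integrable perturbation, this system consists of two $2\times2$ blocks. By Levinson's theorem \cite[Chapter 3]{CoL}, the homogeneous system has a basis consisting of two solutions which grow like $e^r$ times a power of $r$, and two solutions
$$(u_1,k_1,u_2,k_2)=(0,0,r,r)+o(r),\qquad (u_1,k_1,u_2,k_2)=(1,1,0,0)+o(1).$$
The exponentially growing solutions are excluded by Step 1. So, up to an exponentially small term, our solution is a combination of the last two, with coefficients $\mathsf m$ and $\mathsf m_1$. We call $\mathsf m$ the mass. Since $h_2\ge0$, we have $\mathsf m\ge0$. Integrating the other two equations gives
\begin{equation}\label{qas}
\hat q,\ -\hat q',\ \hat q''=\big(\tfrac m2\mathsf m+o(1)\big)rG,\qquad \hat w=O(G).
\end{equation}

\smallskip
\emph{Step 4: the mass is zero.} Integrate Proposition \ref{div} against $\chi_i\phi_S$. By (\ref{transport}), the term containing $DW$ contributes
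$$\tfrac12\av{W\big(\phi_S\omega P-(\phi_S\omega)'Y_1\big)},$$
which vanishes by Step 2. The term $\omega(A+2\psi)Y_1$ contributes zero as well. So does the last term, by (\ref{P0}), since $\av{\phi_S(z^2+|\nabla z|^2)}$ is finite. Hence
\begin{equation}\label{flux}
0\le\av{\phi_S\,\omega\cJ}=-\av{\phi_S'\langle X,\nabla r\rangle}.
\end{equation}

Let $\Omega=W-V(r)$. Up to quadratic terms,
$$\langle X,\nabla r\rangle=\omega\Big(\tfrac12\langle\nabla\Omega,\nabla r\rangle+V\big((\sigma+\tfrac p2)\Omega+\mu w\big)\Big).$$
Moreover $\hat\Omega\approx-Vh_1-2V\hat q'+2\nu\hat q$. By (\ref{qas}), both $\hat\Omega$ and $-\hat\Omega'$ are $(m\,\mathsf m+o(1))rG$. By (\ref{bas}) and (\ref{id1}), $\sigma,p\to0$ and $r\omega\to m(m-1)/2$. So as $S\to\infty$ the right side of (\ref{flux}) tends to
$$-\tfrac14m^2(m-1)\,\mathsf m\le0 .$$
It follows that $\mathsf m=0$ and that $\av{\phi_S\,\omega\cJ}=0$ for all $S$. By the last assertion of Proposition \ref{div}, $\hat w=0$ for large $r$.

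\smallskip
\emph{Step 5: the defect has average zero.} Now $k_2\to0$ and $u_1\to\mathsf m_1\ge0$. If $\mathsf m_1>0$, the equation for $h_2$ gives $k_2'\ge cr^{-2}$ for large $r$. Then $k_2<0$, so $h_2=\int_r^\infty Gk_2<0$, which is impossible. Hence $h_j$ and $h_j'$ are $o(G)$.

We have $\Xi=\tau(F)-\nabla f+dF(\nabla r)$. Its linearization is the $\BB$-component of
$$-\operatorname{div}\bh+\tfrac12\nabla\tr\bh-\bh(\nabla f)-\nabla q .$$
Since $\hat\Xi=0$, we get $\hat q'=o(G)$. Therefore $\hat\Theta=o(G)$.

Finally, apply (\ref{super}) with $u=\Theta$ and $\phi=(C-e^{-r/2})\phi_S\ge0$. The right side vanishes by (\ref{P0}). On the left, $\phi'+W\phi''\ge\frac14e^{-r/2}$ for $r\le S$, and the contribution of $[S,S+1]$ tends to $0$. Thus $\av{\Theta1_{\{r\le L_1\}}}=0$, the desired contradiction.
\end{proof}

\section{\bf Rigidity}

It remains to exclude a defect which grows exponentially from $t=-\infty$. We use the Ricci tensor as a barrier, as in \cite{AC,B2}.

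\begin{proof}[Proof of Theorem \ref{rigid}]
Fix a small $\eps$. Proposition \ref{decay}, Lemma \ref{reg}, (\ref{local}) and (\ref{ext}) show that for some $t_1$,
\begin{equation}\label{small}
|\bh|\le Ce^{\eps t-\rho/2}\qquad\text{on }M\times(-\infty,t_1].
\end{equation}
After decreasing $t_1$, $\bF$ is a covering of $\BB\times\RR$, and hence a diffeomorphism.

Let $\Phi=\bh+K|\bh|^2\,\mathrm{Id}$ with $K$ large, and let $\Pi=(\Ric_\BB+dy^2)\circ\bF$. Then $|\bh|\le C\tr\Phi$ and $\Pi\ge c(1+\rho)^{-2}\mathrm{Id}$. By (\ref{heq}) and the soliton identity $\cL\Ric_\BB=-2\cR(\Ric_\BB)$,
$$\Box\Phi\le2\cR(\Phi)+C|\bh|^2\,\mathrm{Id},\qquad \Box\Pi\ge2\cR(\Pi)-C|\bh|\,\mathrm{Id}.$$
For $s<t_1$, let $a(t)$ solve $a'=C_1e^{\eps t}a$ with $a(s)=C_1e^{\eps s}$, where $C_1$ is large. Let $u$ be the largest eigenvalue of $\Phi-a\Pi$. It is bounded, and $u\le0$ at time $s$ by (\ref{small}). Where $u>0$ we have $|\bh|\le C(a+u)$, so
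$$\Box u\le Cu+Ca|\bh|-ca'(1+\rho)^{-2}\le Cu .$$
Hence $\Phi\le a\Pi\le Ce^{\eps s}\Pi$ on $[s,t_1]$. Letting $s\to-\infty$ gives $\bh=0$.

So $\bF$ is an isometry for $t\le t_1$. By (\ref{hm}), the map $(T_{-t}\circ F,b)$ does not depend on $t$, and it pulls $\bar g(t)$ back to $g(t)$. By forward uniqueness \cite{CZ}, this remains true for all later times.
\end{proof}

Theorem \ref{main} follows, as explained in section 1.

\section{\bf Some consequences}

The case of a neck is contained in Theorem \ref{rigid}. In particular, the soliton hypothesis in \cite{CL} can be replaced by dominance of the linear mode.

\begin{corollary}\label{neck}
Let $(M,g(t))$ be an ancient flow asymptotic to $\RR^k\times S^{n-k}$, where $k\in\{1,2\}$ and $n-k\ge2$. Unless the quadratic mode is dominant, the flow is, up to parabolic rescaling, one of the following:
\begin{enumerate}
\item the round shrinking cylinder;
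\item the product of $\RR^{k-1}$ and the Bryant soliton of dimension $n-k+1$.
\end{enumerate}
\end{corollary}

\begin{proof}
By the dichotomy in \cite{BL} and Theorem \ref{main}, we need only consider $k=1$ with dominant linear mode. By \cite[Theorem 1.3]{BL}, the estimates of Definition \ref{asym} then hold with the factor $\RR$ omitted. So Theorem \ref{rigid} applies to $M\times\RR$. The isometry with $\BB\times\RR$ preserves the line factor, because $\BB$ has positive curvature.
\end{proof}

In dimension four these are all the round cylinders $\RR^k\times S^{4-k}$. Bamler and Lai attach to each asymptotically cylindrical flow an invariant $\mathsf Q$, which vanishes exactly when the quadratic mode is not dominant \cite[section 1.2]{BL}. We thus obtain the following statement.

\begin{corollary}
Up to parabolic rescaling, the only four-dimensional ancient flows asymptotic to $\RR\times S^3$ or $\RR^2\times S^2$ with $\mathsf Q=0$ are the two shrinking cylinders, the Bryant soliton, and the product of the three-dimensional Bryant soliton and a line. In particular they have nonnegative curvature operator.
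\end{corollary}

The assumption $k\le2$ is essential to our proof of Proposition \ref{div}. With more flat directions, $w$ is replaced by a sum of $k-1$ such terms, which need not be at most $1$, and our estimate for $\Gamma_2$ fails. We do not obtain a result for $k\ge3$.

\end{document}
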